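\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bfg}{\mathbf{g}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bfp}{\mathbf{p}}
\newcommand{\bfV}{\mathbf{V}}
\newcommand{\bfW}{\mathbf{W}}
\newcommand{\bfX}{\mathbf{X}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\bpi}{\boldsymbol{\pi}}
\newcommand{\bLa}{\boldsymbol{\Lambda}}
\newcommand{\dy}[2]{\langle #1\rangle_{#2}}
\begin{document}

\title[Uniqueness for wave maps]{\bf Unconditional uniqueness for finite energy wave maps in two space dimensions with arbitrary compact target}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
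Wave maps from $\R^{1+2}$ into an arbitrary closed Riemannian manifold are unique in $C^0([0,T],\dot H^1\times L^2)$. Moreover, all data of finite energy have exactly one global weak solution with nonincreasing energy. No symmetry or curvature condition is imposed on the target. The proof combines duality with the null form estimates of Tao, Tataru and Sterbenz-Tataru. These are applied to Jacobi fields along a flow which is smoothed at a hierarchy of scales.
\end{abstract}
\maketitle
\renewcommand{\thefootnote}{\fnsymbol{footnote}}
\footnotetext{\hspace{-1.5em}{\it 2020 Mathematics Subject Classification:} 35L71, 35A02, 58J45}

\section{Introduction and main results}
We study the Cauchy problem for the wave map equation in two space dimensions
\begin{equation}\label{1}
\Box u=-A(u)(\partial^\alpha u,\partial_\alpha u)
\end{equation}
under the initial condition
\begin{equation}\label{2}
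u[0]=(u_0,u_1)\,.
\end{equation}
The unknown takes values in a smooth compact manifold $\cN\subset\R^d$ without boundary, and $A$ is the second fundamental form. We write $\Box=\partial^\alpha\partial_\alpha=-\partial_t^2+\Delta$, $\partial=(\partial_t,\nabla)$ and $u[t]=(u(t),\partial_tu(t))$. Fix $\Pi\in C_0^\infty(\R^d,\R^d)$ which is the nearest point projection near $\cN$, and put
$$\pi(p)=d\Pi(\Pi p)\,,\qquad A(p)(X,Y)=-d^2\Pi(\Pi p)(\pi(p)X,\pi(p)Y)\,.$$
For $p\in\cN$ the matrix $\pi(p)$ is the orthogonal projection onto $T_p\cN$, and $A(p)$ is a symmetric form with values in the normal space.

By {\it data} we mean a map $(u_0,u_1):\R^2\to T\cN$ with finite energy $\|\nabla u_0\|_{L^2}^2+\|u_1\|_{L^2}^2$. A {\it weak solution} on $[0,T]\times\Omega$ is an $\cN$-valued map with $\partial u\in L^\infty([0,T],L^2(\Omega))$ which solves (\ref{1}) in the sense of distributions. We always take the representative for which $u$ is continuous in $L^2_{loc}$ and $\partial u$ is weakly continuous in $L^2$. Then $u[t]$ and $E(t)=\|\partial u(t)\|_{L^2}^2$ are defined for every $t$.

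In one space dimension the energy is subcritical, and weak solutions are unique by a theorem of Zhou \cite{Z}. In three space dimensions it is supercritical and uniqueness of weak solutions fails, see Widmayer \cite{W}. In dimensions $n\ge4$ Shatah and Struwe \cite{SS} solved the problem for small data in the critical space $\dot H^{n/2}\times\dot H^{n/2-1}$, with uniqueness under an additional space-time bound. This bound was removed by Masmoudi and Planchon \cite{MP}.

In two space dimensions the energy is critical. Global weak solutions were constructed by Shatah \cite{Sh} for spheres and by M\"uller and Struwe \cite{MS} for all closed targets. Global regularity for small energy is due to Tao \cite{T} for spheres and to Tataru \cite{Ta} in general. Tataru also obtained finite energy solutions which are unique as limits of smooth solutions. Struwe \cite{St} showed that a smooth solution is unique among the weak solutions which obey the energy inequality, and d'Ancona and Georgiev \cite{DG} proved nonuniqueness below the energy space. These results leave open whether a solution in the energy class is determined by its data.

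We answer this question for every closed target. The analogous question was studied by Pecher \cite{P} for the cubic Dirac equation, by a method which builds on \cite{AFS}. There the nonlinearity is paired with a dual function, the pairing exhibits null forms, and bilinear estimates are applied to them. Unconditional uniqueness follows once an arbitrary solution is placed in the spaces in which these estimates hold, and this last step costs a quarter of a derivative. In our problem no regularity can be spent. We therefore apply the null form estimates only to the dual function and to smooth comparison solutions, and never to $u$.

The dual function is a Jacobi field. We call a solution $\phi$ of (\ref{1}) {\it classical} if it is smooth and, locally in time, constant for large $|x|$. A {\it Jacobi field} along $\phi$ is a smooth solution $V=\pi(\phi)V$ of the linearized equation
$$\Box V=-2A(\phi)(\partial^\alpha\phi,\partial_\alpha V)-(dA(\phi)V)(\partial^\alpha\phi,\partial_\alpha\phi)\,.$$
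Let $Q(f,g)=\partial^\alpha f\,\partial_\alpha g$ and $B^a_{bc}=A^a_{bc}-A^b_{ac}$. Differentiating $A^b_{ac}(\phi)V^b=0$ we can write the equation in the antisymmetric form familiar from \cite{H} and \cite{T}:
\begin{equation}\label{3}
\Box V^a=-2B^a_{bc}(\phi)Q(\phi^c,V^b)+G^a_{bce}(\phi)V^bQ(\phi^c,\phi^e)\,.
\end{equation}
From now on indices are suppressed, and $G$ stands for various smooth functions which are bounded with all their derivatives. Since $A$ is normal, pairing the equation with $V$ gives
\begin{equation}\label{4}
\Box|V|^2=2Q(V,V)+G(\phi)(V,V)\,Q(\phi,\phi)\,.
\end{equation}
The right hand side consists of null forms only.

Cauchy data of arbitrary functions are written as pairs $\bff=(f,\dot f)$. We compute with pairs in such a way that $f\mapsto f[t]$ respects all operations:
$$\bff\bfg=(fg,\dot fg+f\dot g)\,,\qquad G(\bff)=(G(f),dG(f)\dot f)\,,\qquad|\bff|^2=\bff\cdot\bff\,.$$
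Each smooth, compactly supported pair $\bfX=\pi(\phi)[t]\,\bfX$ is the Cauchy datum of a Jacobi field. Such pairs are called {\it tangent}. For two Jacobi fields $V,W$ the symmetry of the Weingarten map gives $V\cdot\Box W=W\cdot\Box V$. So, if one of them has compact support in $x$, then
$$\omega(V[t],W[t])=\int(V\cdot\partial_tW-\partial_tV\cdot W)\,dx$$
is independent of $t$.

Let $\rho\ge0$ be smooth, radial and supported in the unit ball, with integral one. Put $f^y=f(\cdot-y)$. The symbol $\E$ denotes the average over the variables $y,y',\dots$, each with respect to $\lambda^2\rho(\lambda y)\,dy$. We define
$$J_\lambda f=\E f^y\,,\qquad\cT_\lambda\bff=\Pi(J_\lambda\bff)\,.$$
This way of smoothing maps goes back to Schoen and Uhlenbeck \cite{SU}. A similar truncation of wave map data is used in \cite{ST}.

The plan of the proof is as follows. For a weak solution $u$ the map $\Pi(J_\lambda u)$ solves (\ref{1}) up to an error which tends to zero in $L^1_{xt}$, with no rate. By the nonlinear variation of constants formula (cf.\ Alekseev \cite{Al}, and Bressan \cite{B} for its use in a uniqueness proof) it would suffice to bound Jacobi fields in $L^\infty$. But the energy does not control them. If $\gamma$ is a unit speed geodesic in a hyperbolic surface and $f$ is a free wave, then $\sinh f$ times the unit normal is a Jacobi field along $\gamma(f)$.

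We therefore change the comparison flow. For a large number $K$ we apply $\cT_\lambda$ after a time at most $K/\lambda$, for $\lambda=K^3,K^5,\dots$. By dispersion these operations cause a total error of size $K^{-1/8}$. Because of (\ref{4}), each block of frequencies now increases the dual field only by a factor $e^{C\sigma^2}$, where $\sigma$ is the $l^1$-norm of the comparison solution in this block. For energy $\epsilon^2$ the product of these factors is at most $K^{C\epsilon^2}$, however many blocks there are. For small $\epsilon$ the gain exceeds the loss.

We turn to the function spaces. Let $f_k=P_kf$, $k\in\mathbb Z$, be the Littlewood-Paley pieces with respect to $x$. Constants are included in $f_{<k}$. For pairs we put
$$\|\bff\|_E^2=\|\nabla f\|_{L^2}^2+\|\dot f\|_{L^2}^2\,,\qquad\dy{\bff}{k}=\|P_k\bff\|_E\,.$$
For a compact interval $I$ let $S=S[I]$ and $N=N[I]$ be the spaces of Tataru and Tao in the version of \cite{ST}. They are defined by restriction from $\R^{1+2}$, they are compatible with translations and dyadic scaling, and
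$$\|f\|_S^2\sim\|f\|_{L^\infty_{xt}}^2+\sum_k\|f_k\|_S^2\,,\qquad\|F\|_N^2\sim\sum_k\|F_k\|_N^2\,.$$
Apart from this we only use the next two propositions, in which $0<\delta<1$ is a fixed small number and the constants do not depend on $I$.

\begin{prop}\label{P1}
For $t\in I$ one has
\begin{gather}
\|\partial f_k\|_{L^\infty_tL^2_x}+2^{k/8}\|f_k\|_{L^8_tL^\infty_x}\lesssim\|f_k\|_S\lesssim\dy{f[t]}{k}+\|\Box f_k\|_N\,,\label{5}\\
\|fg\|_S\lesssim\|f\|_S\|g\|_S\,,\qquad\|P_k(fg_j)\|_S\lesssim2^{-(j-k)_+}\|f\|_S\|g_j\|_S\,,\label{6}\\
\|F\|_N\lesssim\|F\|_{L^1_tL^2_x}\,,\qquad\|P_k(f_{<k-10}F_j)\|_N\lesssim\|f\|_S\|F_j\|_N\,.\label{7}
\end{gather}
For $l\ge l'$ the null form satisfies
\begin{gather}
\|P_kQ(f_l,g_{l'})\|_N\lesssim2^{-\delta(l-k)}\|f_l\|_S\|g_{l'}\|_S\,,\label{8}\\
\|P_k(m_jQ(f_l,g_{l'}))\|_N\lesssim2^{-\delta(\max(j,l)-k)}2^{-\delta(j-l')_+}\|m_j\|_S\|f_l\|_S\|g_{l'}\|_S\,.\label{9}
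\end{gather}
If $\|f\|_S\lesssim1$, then
\begin{equation}\label{10}
\|G(f)\|_S\lesssim1\,,\qquad\|P_kG(f)\|_S\lesssim\sum_l2^{-\delta|k-l|}\|f_l\|_S\,.
\end{equation}
\end{prop}
\begin{proof}
See \cite{ST}, Proposition 2.3, which collects results of \cite{T} and \cite{Ta}. The energy and Strichartz norms in (\ref{5}) are part of the definition of $S$ in \cite{ST}.
\end{proof}

\begin{prop}\label{P2}
Smooth data of sufficiently small energy, constant outside a compact set, have a global classical solution $\phi$. For $t\in I$ it satisfies
\begin{equation}\label{11}
\|\phi_k\|_S\lesssim\sum_l2^{-\delta|k-l|}\dy{\phi[t]}{l}\,.
\end{equation}
With a fixed integer $q\ge20$ one has for all $\psi$
\begin{equation}\label{12}
\|\psi_k\|_S\lesssim\dy{\psi[t]}{k}+\|\Box\psi_k+2B(\phi)_{<k-q}Q(\phi_{<k-q},\psi_k)\|_N\,.
\end{equation}
Arbitrary data of sufficiently small energy have a global weak solution with conserved energy, which is a limit of classical solutions in $C^0_t(H^1_{loc}\times L^2_{loc})$.
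\end{prop}
\begin{proof}
See \cite{Ta} and \cite{ST}, Theorem 1.1. The frequency envelope bound (\ref{11}) is also contained in \cite{ST}, Theorem 4.1. Estimate (\ref{12}) is \cite{ST}, Proposition 3.2. The auxiliary norms in its hypothesis are bounded for wave maps which are bounded in $S$, see \cite{ST}, Section 3.
\end{proof}

Our basic result is local. It assumes neither strong continuity in time nor an energy inequality.

\begin{theorem}\label{T1}
There is $\epsilon_0=\epsilon_0(\cN)>0$ with the following property. Let $0<T\le r$, and let $u,\tilde u$ be weak solutions on $[0,T]\times B_{8r}$ with $u[0]=\tilde u[0]$ and
$$\|\partial u(t)\|_{L^2(B_{8r})}\le\epsilon_0\,,\qquad\|\partial\tilde u(t)\|_{L^2(B_{8r})}\le\epsilon_0\qquad(0\le t\le T)\,.$$
Then $u=\tilde u$ on $[0,T]\times B_r$.
\end{theorem}

For data of any size it has two consequences.

\begin{theorem}\label{T2}
The problem (\ref{1}),(\ref{2}) has at most one weak solution on $[0,T]\times\R^2$ with
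\begin{equation}\label{13}
\limsup_{s\downarrow t}E(s)\le E(t)+\epsilon_0^2/4\qquad(0\le t<T)\,.
\end{equation}
In particular, solutions are unconditionally unique in $C^0([0,T],\dot H^1\times L^2)$.
\end{theorem}

\begin{theorem}\label{T3}
For all data the problem (\ref{1}),(\ref{2}) has exactly one weak solution on $[0,\infty)\times\R^2$ with nonincreasing energy. Its energy is piecewise constant with finitely many jumps, and $\partial u$ is continuous in $L^2$ at all other times.
\end{theorem}

These statements are the hyperbolic counterparts of the uniqueness theorems of Freire \cite{F} and Rupflin \cite{R} for the harmonic map heat flow. Condition (\ref{13}) cannot be omitted. For $\cN=S^2$ the solutions of Krieger, Schlag and Tataru \cite{KST} concentrate a harmonic map in finite time. If such a solution is run backwards from the blow-up time, it is a weak solution whose energy jumps upwards at the initial time. It thus differs from the solution of Theorem \ref{T3}.

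Throughout, $\theta=\delta/20$. Constants depend only on $\cN$ and on the fixed cutoff functions, unless a subscript indicates otherwise. For a positive sequence $a=(a_k)$ we write
$$\|\bff\|_a=\sum_ka_k\dy{\bff}{k}\,,\quad\|f\|_{S,a}=\sum_ka_k\|f_k\|_S\,,\quad\|F\|_{N,a}=\sum_ka_k\|F_k\|_N\,.$$
The constant sequence is denoted by $1$. Given a dyadic number $h\le1$ we put
$$w_k=\min(1,2^kh)^\theta\,,\qquad\|\bff\|_*=\|f\|_{L^\infty}+\|\bff\|_E+\|\bff\|_w\,.$$

\section{Proof of the Theorems}
\begin{proof}[{\bf Proof of Theorem \ref{T1}}]
By scaling we may take $r=1$. Apply the next proposition to $u$ and $\tilde u$, which give the same functions $\Phi_{K,n}$, and let $K\to\infty$. We obtain $\int g\cdot(u-\tilde u)(t_0)\,dx=0$ for all $g\in C_0^\infty(B_1)$ and $0<t_0\le T$.
\end{proof}

\begin{prop}\label{P3}
Let $\epsilon_0$ be sufficiently small, $0<t_0\le1$ and $g\in C_0^\infty(B_1,\R^d)$. Let $u$ be a weak solution on $[0,t_0]\times B_8$ with $\|\partial u(t)\|_{L^2(B_8)}\le\epsilon_0$ for all $t$. For every sufficiently large dyadic $K$ there are functions $\Phi_{K,n}$ on $[0,1]$, $n\ge2$, which depend on $u$ only through $u[0]$, such that
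$$\limsup_{n\to\infty}\int_0^1\Big|\int g\cdot u(t_0)\,dx-\Phi_{K,n}(\zeta)\Big|\,d\zeta\le C_gK^{-1/16}\,.$$
\end{prop}

We need five lemmas. The first one gives the null form estimates on a short time interval, where low frequencies have little effect.

\begin{lemma}\label{L1}
Let $|I|\le h$ and $l\ge l'$. Then
\begin{align}
\|P_k(mQ(f_l,g_{l'}))\|_N&\lesssim2^{-5\theta|k-l|}w_{l'}^3\|m\|_S\|f_l\|_S\|g_{l'}\|_S\,,\label{14}\\
\|P_k(mv_jQ(f_l,g_{l'}))\|_N&\lesssim2^{-5\theta(|k-l|+(j-l')_+)}w_{l'}^3\|m\|_S\|v_j\|_S\|f_l\|_S\|g_{l'}\|_S\,,\label{15}\\
\|mQ(f,g)\|_{N,1/w}&\lesssim\|m\|_S\|f\|_{S,w}\|g\|_{S,w}\,.\label{16}
\end{align}
\end{lemma}
\begin{proof}
The left hand side of (\ref{9}) vanishes unless $k\le\max(j,l)+O(1)$. In that case $|k-l|\le\max(j,l)-k+(j-l')_++O(1)$, so the coefficient in (\ref{9}) is
$$\lesssim2^{-\frac\delta2|k-l|}\,2^{-\frac\delta2(\max(j,l)-k)}\,2^{-\frac\delta2(j-l')_+}\,.$$
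For (\ref{14}) we sum this over $j\ge k-10$ by means of the second factor, and treat $m_{<k-10}$ by (\ref{7}) and (\ref{8}). For (\ref{15}) with $j>l'$ we decompose $mv_j$ into dyadic pieces, and sum by means of the third factor and (\ref{6}). If $j\le l'$ we simply replace $m$ by $mv_j$.

This proves both estimates with $10\theta$ in place of $5\theta$ and without the factor $w_{l'}^3$. On the other hand, Bernstein's inequality gives
$$\|mQ(f_l,g_{l'})\|_{L^1_tL^2_x}\lesssim2^{l'}h\,\|m\|_{L^\infty}\|f_l\|_S\|g_{l'}\|_S\,.$$
Geometric means yield (\ref{14}) and (\ref{15}), because $3\theta\le\frac12$. Finally (\ref{16}) follows from (\ref{14}), since $\sum_kw_k^{-1}2^{-5\theta|k-l|}\lesssim w_l^{-1}$ and $w_{l'}^3\le w_l^2w_{l'}$.
\end{proof}

In the remaining lemmas $\epsilon>0$ is sufficiently small. Notice that $\sigma$ is not assumed to be small.

\begin{lemma}\label{L2}
Let $\phi$ be a classical solution of energy at most $\epsilon^2$, $|I|\le h$, $t\in I$ and $\|\phi\|_{S,w}\le\sigma$. Every Jacobi field $V$ along $\phi$ with compact support in $x$ satisfies
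$$\|V\|_S+\|V\|_{S,w}\lesssim e^{C\sigma}\|V[t]\|_*\,.$$
\end{lemma}
\begin{proof}
We rescale to $h=1$. Put $\gamma_l=w_l\|\phi_l\|_S$, so that $\gamma_l\lesssim\epsilon w_l$ by (\ref{11}). Let
$$\mu_k=\exp\Big(-L\sum_{l\le k}\gamma_l\Big)\,,$$
where $L$ is a large constant and $L\epsilon\ll1$. The sequence $\mu_k$ is nonincreasing, and $\mu_{l-1}-\mu_l\ge L\gamma_l\mu_l$. We have
\begin{equation}\label{17}
e^{-L\sigma}\le\mu_k\le1\,,\quad\mu_0\sim1\,,\quad\mu_{k-1}\le2^\theta\mu_k\,,\quad\sum_{l\ge j}\gamma_l\mu_l\lesssim L^{-1}\mu_j\,.
\end{equation}
Let $y_j=w_j\|V_j\|_S$ and $X=\|V_{\le0}\|_S+\sum_j\mu_jy_j$. This is finite by (\ref{5}) and (\ref{7}). With $b=B(\phi)$ define
$$F_k=\Box V_k\quad(k\le0)\,,\qquad F_k=\Box V_k+2b_{<k-q}Q(\phi_{<k-q},V_k)\quad(k\ge1)\,.$$
By (\ref{5}) and (\ref{12}) we have $\|V_k\|_S\lesssim\dy{V[t]}{k}+\|F_k\|_N$ for all $k$. Integration in time gives $\|V_{\le0}\|_{L^\infty}\lesssim\|V(t)\|_{L^\infty}+\sum_{k\le0}2^k\|V_k\|_S$. Hence
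$$X\lesssim\|V[t]\|_*+\sum_k\mu_k\|F_k\|_N\,.$$
We claim that the last sum is $\lesssim(L^{-1}+\epsilon)X$. It can then be absorbed, and the lemma follows from $\mu_k\ge e^{-L\sigma}$. By (\ref{3}) there are four contributions to the sum.

\noindent{\bf Case 1:} $P_k(G(\phi)VQ(\phi,\phi))$.\\
By (\ref{14}) and (\ref{17}) the part $V_{\le0}$ contributes
$$\lesssim\|V_{\le0}\|_S\sum_{l\ge l'}\mu_l\gamma_l\gamma_{l'}\lesssim L^{-2}X\,.$$
By (\ref{15}) and (\ref{17}) the part $V_j$, $j\ge1$, contributes
$$\lesssim y_j\sum_{l\ge l'}2^{-5\theta(j-l')_+}\mu_l\gamma_l\gamma_{l'}\lesssim L^{-1}y_j\sum_{l'}2^{-5\theta(j-l')_+}\mu_{l'}\gamma_{l'}\lesssim L^{-1}\mu_jy_j\,.$$

\noindent{\bf Case 2:} $P_k(bQ(\phi_l,V_j))$, where $l\ge k-q$ or $k\le0$.\\
{\bf Case 2.1:} $l\ge j$. We use (\ref{14}). Summation over $k$ and $l$ gives $y_j\sum_{l\ge j}\mu_l\gamma_l\lesssim L^{-1}\mu_jy_j$.\\
{\bf Case 2.2:} $l<j$. By (\ref{14}) the $N$-norm is $\lesssim\epsilon2^{-5\theta|k-j|}w_ly_j$. The sum of $w_l$ over the permitted $l$ is $\lesssim1+|k-j|$. Summation over $k$ with the weight $\mu_k$ gives $\epsilon\mu_jy_j$.

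\noindent{\bf Case 3:} $P_k(b_{\ge k-q}Q(\phi_{<k-q},V_j))$, where $k\ge1$.\\
By (\ref{9}) the $N$-norm is
$$\lesssim\epsilon\|V_j\|_S\sum_{l<k-q\le i}2^{-\delta(\max(i,j)-k)}2^{-\delta(i-\min(l,j))}\lesssim\epsilon2^{-10\theta|k-j|}\|V_j\|_S\,.$$
Since $k\ge1$, this is at most $C\epsilon2^{-5\theta|k-j|}y_j$. Summation over $k$ again gives $\epsilon\mu_jy_j$.

\noindent{\bf Case 4:} $P_k(b'Q(\phi',V))-b'Q(\phi',V_k)$, where $k\ge1$, $b'=b_{<k-q}$ and $\phi'=\phi_{<k-q}$.\\
Only the $V_j$ with $|j-k|\le3$ contribute. For these we have to integrate
$$(b'^{\,z}-b')Q(\phi'^{\,z},V_j^z)+b'Q(\phi'^{\,z}-\phi',V_j^z)$$
in $z$ against the kernel of $P_k$. Both terms have frequency $\sim2^k$, and $\|P_l(f^z-f)\|_S\lesssim2^l|z|\,\|f_l\|_S$. By (\ref{9}) and (\ref{14}) the $N$-norm of the integral is
$$\lesssim\epsilon y_j\Big(\sum_{i,l<k}2^{i-k}2^{-\delta(i-l)_+}+\sum_{l<k}2^{l-k}\Big)\lesssim\epsilon y_j\,.$$
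This proves the claim.
\end{proof}

\begin{lemma}\label{L3}
Let $\bff$ be a smooth pair with compact support, and let $\bfm,\bfg$ be smooth pairs of the form $(\mathrm{const},0)$ outside a compact set. Let $|z|\le2h$. Then $\|\bff\|_*\lesssim\|\bff\|_1\le\|\bff\|_{1/w}$, and
\begin{gather}
\|\bfm\bff\|_{1/w}\lesssim\|\bfm\|_*\|\bff\|_{1/w}\,,\qquad\|\bfg^z-\bfg\|_{1/w}\lesssim\|\bfg\|_w\,,\label{18}\\
\|(0,\dot m\,(g^z-g))\|_{1/w}\lesssim\|\bfm\|_w\|\bfg\|_w\,.\label{19}
\end{gather}
\end{lemma}
\begin{proof}
Bernstein's inequality gives the first assertion, as well as
$$\dy{\bfm_{<k-5}\bff}{k}\lesssim\|\bfm\|_*\sum_{|j-k|\le3}\dy{\bff}{j}\,,\qquad\dy{\bfm_l\bff_j}{k}\lesssim2^{k-\max(l,j)}\dy{\bfm}{l}\dy{\bff}{j}\,.$$
We sum the second bound over $k\le l+5$ with the weight $1/w_k$, and use
$$\sum_lw_l^{-1}2^{-(j-l)_+}\dy{\bfm}{l}\lesssim w_j^{-1}\|\bfm\|_*\,.$$
This proves the product estimate in (\ref{18}). Next,
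$$\dy{\bfg^z-\bfg}{j}\lesssim\min(1,2^jh)\dy{\bfg}{j}\le w_j^3\dy{\bfg}{j}\,,$$
so that even $\|\bfg^z-\bfg\|_{1/w^2}\lesssim\|\bfg\|_w$. Finally
$$\|P_k(\dot m_lf_j)\|_{L^2}\lesssim2^{k-\max(l,j)}2^{-(j-l)_+}\dy{\bfm}{l}\dy{\bff}{j}\,.$$
Summation over $k\le\max(l,j)+3$ with the weight $1/w_k$ produces the coefficient $w_{\max(l,j)}^{-1}2^{-(j-l)_+}\le w_lw_j^{-2}$. The choice $\bff=\bfg^z-\bfg$ gives (\ref{19}).
\end{proof}

The operator $\cT_\lambda$ decreases the energy, and the loss of energy controls its effect.

\begin{lemma}\label{L4}
{\rm(a)} Let $\bff$ be data, constant outside a compact set, with $\|\bff\|_E\le\epsilon$. Define $D\ge0$ by $D^2=\|\bff\|_E^2-\|J_\lambda\bff\|_E^2$. Then $\cT_\lambda\bff$ are smooth data, $\|\Pi(J_\lambda f)-f\|_{L^2}\lesssim\lambda^{-1}$, and
\begin{equation}\label{20}
\|\cT_\lambda\bff\|_E^2\le\|\bff\|_E^2-\tfrac12D^2\,,\qquad\|\cT_\lambda\bff-\bff\|_E+\lambda^{-1}\|\nabla\cT_\lambda\bff\|_E\lesssim D\,.
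\end{equation}
{\rm(b)} Let $u$ be a weak solution on $I\times B_{R+3/\lambda}$, $R\le\infty$, with energy at most $\epsilon^2$. Put $v=\Pi(J_\lambda u)$ and $e_\lambda(u)=\pi(v)\Box v$. At almost every time
\begin{equation}\label{21}
\|e_\lambda(u)\|_{L^1(B_R)}\lesssim\sup_{|z|\le2/\lambda}\int_{B_{R+1/\lambda}}|u^z-u|\,|\partial u|^2\,dx\,.
\end{equation}
\end{lemma}
\begin{proof}
(a) Write $\bar f=J_\lambda f$, $\partial f=(\dot f,\nabla f)$ and $\partial\bar f=J_\lambda\partial f$. By Poincar\'e's inequality the distance of $\bar f$ from $\cN$ is $O(\epsilon)$, so $\cT_\lambda\bff$ are smooth data. For $|y|\le1/\lambda$ we have $\|f^y-\bar f\|_{L^2}\lesssim\epsilon/\lambda$, which gives the $L^2$-bound. Since $1-\hat\rho(\xi)^2\sim\min(1,|\xi|^2)$, we also have
$$\|\bff^y-J_\lambda\bff\|_E+\lambda^{-1}\|\nabla J_\lambda\bff\|_E\lesssim D\,.$$
The inequality $\|F\|_{L^4}^2\lesssim\|F\|_{L^2}\|\nabla F\|_{L^2}$ now gives
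\begin{equation}\label{22}
\|\partial\bar f\|_{L^4}^2\lesssim\epsilon\lambda D\,,\qquad\|f^y-\bar f\|_{L^4}^2\lesssim\epsilon\lambda^{-1}D\,.
\end{equation}
As $f^y=\Pi(f^y)$ and $\E(f^y-\bar f)=0$, Taylor's formula shows
\begin{equation}\label{23}
\nu:=\bar f-\Pi(\bar f)=\E\,G(\bar f,f^y)(f^y-\bar f,f^y-\bar f)\,.
\end{equation}
The operator norm of $d\Pi(\bar f)$ is at most $1+C|\nu|$. Therefore
$$\|\cT_\lambda\bff\|_E^2\le\|J_\lambda\bff\|_E^2+C\|\nu\|_{L^2}\|\partial\bar f\|_{L^4}^2\le\|\bff\|_E^2-(1-C\epsilon^2)D^2\,.$$
The second estimate in (\ref{20}) follows from (\ref{22}) and the pointwise bounds
\begin{align*}
|d\Pi(\bar f)\partial\bar f-\partial f|&\lesssim|\bar f-f|\,|\partial\bar f|+|\partial\bar f-\partial f|\,,\\
|\nabla(d\Pi(\bar f)\partial\bar f)|&\lesssim|\partial\bar f|^2+|\nabla\partial\bar f|\,.
\end{align*}

(b) With $\bar u=J_\lambda u$, equation (\ref{1}) gives
\begin{align*}
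e_\lambda(u)=\E\,\pi(\bar u)\big[&-d\Pi(\bar u)A(u^y)(\partial^\alpha u^y,\partial_\alpha u^y)\\
&+d^2\Pi(\bar u)\big(\pi(u^y)\partial^\alpha u^y,\pi(u^{y'})\partial_\alpha u^{y'}\big)\big]\,.
\end{align*}
Both terms vanish if $\bar u$ and $u^{y'}$ are replaced by $u^y$ in all coefficients. Using $|u^y-\bar u|\le\E_{y''}|u^y-u^{y''}|$ and the triangle inequality we obtain
$$|e_\lambda(u)|\lesssim\E\,|u^{y'}-u^y|\,|\partial u^y|^2\,.$$
Integration in $x$ gives (\ref{21}).
\end{proof}

The next lemma describes the adjoint of $d\cT_\lambda$ with respect to $\omega$. It differs from $J_\lambda$ by a term of first order, but its effect on the squared length differs from $J_\lambda$ only by terms of second order.

\begin{lemma}\label{L5}
Let $\phi$ be a classical solution of energy at most $\epsilon^2$, $t\in I$, $\lambda h\ge1$ and $\|\phi\|_{S,w}\le\sigma$. Let $\bfX$ be tangent to $\cT_\lambda\phi[t]$. Then there is a pair $\bfV$, tangent to $\phi[t]$ and supported within distance $1/\lambda$ of the support of $\bfX$, such that
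\begin{equation}\label{24}
\omega(\bfV,W[t])=\omega(\bfX,d\cT_\lambda(\phi[t])W[t])
\end{equation}
for all Jacobi fields $W$ along $\phi$. It satisfies
\begin{align}
\|\bfV-J_\lambda\bfX\|_{1/w}&\lesssim\sigma e^{C\sigma}\|\bfX\|_*\,,\label{25}\\
\big\|\,|\bfV|^2-J_\lambda|\bfX|^2\big\|_1&\lesssim\|\bfX\|_w^2+\sigma^2e^{C\sigma}\|\bfX\|_*^2\,.\label{26}
\end{align}
\end{lemma}
\begin{proof}
Let $\bar\phi=J_\lambda\phi$ and
$$\bpi=\pi(\phi)[t]\,,\qquad\bar\bpi=\pi(\bar\phi)[t]\,,\qquad\bLa=d\Pi(\bar\phi)[t]\,.$$
Then $d\cT_\lambda(\phi[t])\bfW=\bLa J_\lambda\bfW$ and $\bfX=\bar\bpi\bfX$. For a pair of matrices put $\bfm^*=(m^T,-\dot m^T)$, so that $\omega(\bff,\bfm\bfg)=\omega(\bfm^*\bff,\bfg)$. Differentiating $\pi^2=\pi$ we get $\pi\dot\pi\pi=0$, and hence $\bpi\bpi^*\bpi=\bpi$. It follows that
$$\bfV=\bpi\bpi^*J_\lambda(\bLa^*\bfX)$$
is tangent, has the stated support and satisfies (\ref{24}).

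By (\ref{10}) and (\ref{5}), any pair $\bfm=G(\phi,\bar\phi,\phi^y,\bar\phi^y)[t]$ satisfies $\|\bfm\|_w\lesssim\sigma$ and $\|\bfm\|_*\lesssim1+\sigma$. By (\ref{18}), multiplication by a bounded number of such pairs costs a factor $Ce^{C\sigma}$ in the norm $\|\cdot\|_{1/w}$.

Let us call a pair {\it negligible} if this norm is $\lesssim\sigma^2e^{C\sigma}\|\bfX\|_*$. We show that $\bfV-\bpi J_\lambda\bfX$ is negligible. First, $d\Pi(\bar\phi)-\pi(\bar\phi)=G(\bar\phi)(\bar\phi-\Pi\bar\phi)$. So (\ref{23}) and (\ref{18}) imply $\|\bLa-\bar\bpi\|_{1/w}\lesssim\sigma^2e^{C\sigma}$. Thus, with $\bfp=\bar\bpi^y$ and up to a negligible term, $\bfV$ equals $\E\,\bpi\bpi^*\bfp^*\bfp\,\bfX^y$. Since $\pi\dot\pi\pi=p\dot pp=0$, we have
$$\bpi\bpi^*\bfp^*\bfp=\bpi\bfp-2\big(0,\ \pi\dot\pi(p-\pi)+(\pi-p)\dot pp\big)\,.$$
Moreover
\begin{equation}\label{27}
\bfp-\bpi=\E_{y'}\big(G(\phi,\bar\phi^y)(\phi^{y+y'}-\phi)\big)[t]\,.
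\end{equation}
By (\ref{19}) the correction to $\bpi\bfp$ therefore gives a negligible term. What remains is $\E\,\bpi\bfp\bfX^y=\bpi J_\lambda\bfX$, as claimed.

Next consider the normal part
$$\bfZ=(1-\bpi)J_\lambda\bfX=\E\,(1-\bpi)(\bfp-\bpi)\bfX^y\,.$$
By (\ref{27}) and (\ref{18}) we have $\|\bfZ\|_{1/w}\lesssim\sigma e^{C\sigma}\|\bfX\|_*$. This proves (\ref{25}).

The pair $|\bfV|^2-|\bpi J_\lambda\bfX|^2$ is the product of a negligible pair and of $\bfV+\bpi J_\lambda\bfX$, and $\|\bfV+\bpi J_\lambda\bfX\|_*\lesssim e^{C\sigma}\|\bfX\|_*$. It therefore obeys the bound in (\ref{26}). Since $\bpi$ is symmetric and idempotent, we have
$$|\bpi J_\lambda\bfX|^2=|J_\lambda\bfX|^2-|\bfZ|^2=J_\lambda|\bfX|^2-\tfrac12\E\,|\bfX^y-\bfX^{y'}|^2-|\bfZ|^2\,.$$
(The second equality is the commutator identity used in \cite{CET}.) Applying (\ref{18}) to the last two terms we obtain (\ref{26}).
\end{proof}

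\begin{proof}[{\bf Proof of Prop. \ref{P3}}]
All constants in this proof are independent of $K$ and $n$.

\noindent{\bf Part I:} The comparison flow.

We first extend $u[s]$ to the plane. Choose smooth functions $\chi_0,\chi,\kappa$ as follows:
\begin{itemize}
\item $\chi_0=1$ on $B_4$, and $\chi_0$ is supported in $B_5$;
\item $0\le\chi\le1$, $\chi=1$ on $B_6$, and $\chi$ is supported in $B_7$;
\item $0\le\kappa\le\frac14$, $|\nabla\kappa|\le\frac12$, $\kappa=0$ on $B_5$, and $\kappa=\frac14$ outside $B_6$.
\end{itemize}
Put
$$Rf(x)=\chi(x)\int\rho(y)f(x-\kappa(x)y)\,dy+\frac{1-\chi(x)}{|B_8|}\int_{B_8}f\,dy\,.$$
The maps $x\mapsto x-\kappa(x)y$, $|y|\le1$, are uniformly bi-Lipschitz. By Poincar\'e's inequality, $\|\nabla Ru(s)\|_{L^2}\lesssim\epsilon_0$ and the distance of $Ru(s)$ from $\cN$ is $O(\epsilon_0)$. Therefore
\begin{equation}\label{28}
\bff(s)=\big(\Pi(Ru(s)),\,\chi_0\partial_tu(s)\big)
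\end{equation}
are data. They are constant outside $B_7$, equal to $u[s]$ on $B_4$, and $\|\bff(s)\|_E\le\epsilon:=C\epsilon_0$.

We have $\partial_tu\in L^\infty_tL^2_x$, and $\partial_t^2u\in L^\infty_t(H^{-1}_x+L^1_x)$ by (\ref{1}). So for fixed $\lambda$ the map $s\mapsto\cT_\lambda\bff(s)$ is Lipschitz with values in every $C^m$.

Let
$$h_i=K^{-2i}\,,\qquad\lambda_i=K^{2i+1}=K/h_i\,,\qquad w^{(i)}_k=\min(1,2^kh_i)^\theta\,.$$
We call $(t_1,\dots,t_n)$ {\it admissible} if
$$0\le t_n\le\dots\le t_1\le t_0\qquad\mbox{and}\qquad t_i-t_n\le h_i\quad\mbox{for all }i\,.$$
Define classical solutions $\phi^{(n)},\dots,\phi^{(1)}$ successively by
$$\phi^{(n)}[t_n]=\cT_{\lambda_n}\bff(t_n)\,,\qquad\phi^{(i)}[t_i]=\cT_{\lambda_i}\phi^{(i+1)}[t_i]\quad(1\le i<n)\,,$$
and put
$$\Phi(t_1,\dots,t_n)=\int g\cdot\phi^{(1)}(t_0)\,dx\,.$$
Let $D_i$ be the number $D$ of Lemma \ref{L4} which belongs to the application of $\cT_{\lambda_i}$. By (\ref{20}) and conservation of energy, all $\phi^{(i)}$ have energy at most $\epsilon^2$. Hence they are global, and
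\begin{equation}\label{29}
\sum_{i=1}^nD_i^2\le2\epsilon^2\,.
\end{equation}

The dual fields are defined in the opposite order. Let $V^{(1)}$ be the Jacobi field along $\phi^{(1)}$ with
$$V^{(1)}[t_0]=\big(0,-\pi(\phi^{(1)}(t_0))g\big)\,.$$
Given $\bfX_i:=V^{(i)}[t_i]$, let $V^{(i+1)}$ be the Jacobi field along $\phi^{(i+1)}$ whose datum at $t_i$ is the pair $\bfV$ of Lemma \ref{L5} for $\bfX=\bfX_i$ and $\lambda=\lambda_i$. By finite speed of propagation all $\bfX_i$ are supported in $B_3$.

\medskip\noindent{\bf Part II:} The size of the frequency blocks.

In this part $S=S[0,1]$. For $0\le i<n$ put
$$\sigma_i=\sum_kw_k^{(i)}\|\phi^{(i+1)}_k\|_S\,,\qquad\beta_i^2=\sum_kw_k^{(i)}\|\phi^{(i+1)}_k\|_S^2\,.$$
We claim that for all admissible times
\begin{equation}\label{30}
\sum_i\beta_i^2\lesssim\epsilon^2\,,\qquad\sum_i\sigma_i^2\lesssim\epsilon^2\log K\,.
\end{equation}
Let $a(i,j)^2=\sum_kw_k^{(j)}\|\phi^{(i)}_k\|_S^2$. By (\ref{5}) and (\ref{11}), in all these sums $\|\phi_k\|_S$ may be replaced by $\dy{\phi[t]}{k}$ for any $t\in[0,1]$, up to constant factors. In particular $a(i,j)\lesssim\epsilon$. Taking $t=t_i$ and using (\ref{20}) we get
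\begin{equation}\label{31}
a(i+1,j)\lesssim a(i,j)+D_i\,,\qquad\dy{\phi^{(i)}[t_i]}{k}\lesssim2^{-k}\lambda_iD_i\,.
\end{equation}
For $2^k\le\lambda_i$ one has $w_k^{(i+2)}=K^{-2\theta}w_k^{(i+1)}$. Hence (\ref{31}) implies
$$a(i+1,i+2)\lesssim a(i,i+2)+D_i\lesssim K^{-\theta}a(i,i+1)+D_i\,.$$
For large $K$ this and (\ref{29}) give $\sum_ia(i,i+1)^2\lesssim\epsilon^2$. For $i\ge2$, two applications of (\ref{31}) show
$$\beta_i=a(i+1,i)\lesssim a(i-1,i)+D_{i-1}+D_i\,.$$
This proves the first part of (\ref{30}).

For the second part we evaluate $\sigma_i$ at the time $t_{i+1}$. We use Cauchy-Schwarz for $2^k\le\lambda_{i+1}$ and (\ref{31}) for the other $k$. This gives
$$\sigma_i\lesssim\Big(\sum_{2^k\le\lambda_{i+1}}w_k^{(i)}\Big)^{1/2}\beta_i+D_{i+1}\lesssim(\log K)^{1/2}\beta_i+D_{i+1}\,,$$
and (\ref{30}) follows.

\medskip\noindent{\bf Part III:} The bound for the dual fields.

We show that for all admissible times
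\begin{equation}\label{32}
\|V^{(i)}(t_i)\|_{L^\infty}\le C_gK^{1/16}\qquad(1\le i\le n)\,.
\end{equation}
Since $n$ is arbitrary, we must not lose a constant factor in the step from $i$ to $i+1$. Define
$$H_i=\big\|\,|\bfX_i|^2\big\|_1+\sum_k\dy{\bfX_i}{k}^2\,,\qquad Y_i=\|\bfX_i\|_{w^{(i)}}\,.$$
Fix $1\le i<n$. Let $h=h_i$, $w=w^{(i)}$, $\sigma=\sigma_i$ and $V=V^{(i+1)}$. Let $I\subset[0,1]$ be an interval of length $h$ which contains $t_{i+1}$ and $t_i$. By the first assertion of Lemma \ref{L3}, applied to $|\bfX_i|^2$,
\begin{equation}\label{33}
\|V^{(i)}(t_i)\|_{L^\infty}^2\le\|\bfX_i\|_*^2\lesssim H_i+Y_i^2\,.
\end{equation}
Put $r_i=\sigma e^{C_1\sigma}\|\bfX_i\|_*$ with a sufficiently large constant $C_1$. Lemma \ref{L2} and (\ref{25}) show that
$$\|V\|_S+\|V\|_{S,w}\lesssim e^{C\sigma}\|\bfX_i\|_*\,.$$
We insert this into (\ref{3}) and use (\ref{16}):
\begin{equation}\label{34}
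\|\Box V\|_{N,1/w}\lesssim\sigma\|V\|_{S,w}+\sigma^2\|V\|_S\lesssim r_i\,.
\end{equation}
Together with (\ref{5}) and (\ref{25}) this gives the better bound $\|V\|_{S,w}\lesssim Y_i+r_i$. Now (\ref{4}) and (\ref{16}) yield
\begin{equation}\label{35}
\big\|\Box|V|^2\big\|_{N,1}\lesssim\|V\|_{S,w}^2+\sigma^2\|V\|_S^2\lesssim Y_i^2+r_i^2\,.
\end{equation}

The free wave flow preserves each of the norms $\dy{\cdot}{k}$, and $J_{\lambda_i}$ does not increase them. We estimate the Duhamel terms by (\ref{5}). Then (\ref{26}) and (\ref{35}) imply
$$\big\|\,|\bfX_{i+1}|^2\big\|_1\le\big\|\,|\bfX_i|^2\big\|_1+C(Y_i^2+r_i^2)\,.$$
In the same way (\ref{25}) and (\ref{34}) imply
$$\dy{\bfX_{i+1}}{k}\le\min(1,C2^{-k}\lambda_i)\dy{\bfX_i}{k}+z_k\,,\qquad z_k\ge0\,,\qquad\sum_kz_k/w_k\lesssim r_i\,.$$
Here $\sum_k\dy{\bfX_i}{k}z_k\lesssim Y_ir_i$ and $\sum_kz_k^2\lesssim r_i^2$. Since $\lambda_ih_{i+1}=K^{-1}$, we also have
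$$w_k^{(i+1)}\min(1,C2^{-k}\lambda_i)\lesssim K^{-\theta}w_k^{(i)}\,.$$
For large $K$ we conclude, with some constant $C_2\ge1$,
$$H_{i+1}\le H_i+C_2(Y_i^2+r_i^2)\,,\qquad Y_{i+1}^2\le\tfrac12Y_i^2+Cr_i^2\,.$$
By (\ref{33}) the quantity $M_i=H_i+2C_2Y_i^2$ therefore satisfies
$$M_{i+1}\le M_i+Cr_i^2\le\big(1+C\sigma_i^2e^{2C_1\sigma_i}\big)M_i\le e^{C'\sigma_i^2}M_i\,.$$

It remains to estimate $M_1$. Here we take $h=h_0=1$ and $I=[0,1]$. By (\ref{18}) we have $\|V^{(1)}[t_0]\|_*\le C_g(1+\sigma_0)$, and $|V^{(1)}|^2$ has vanishing data at $t_0$. Lemma \ref{L2} and the first inequality in (\ref{35}) give $M_1\le C_ge^{C\sigma_0}\le C_g'e^{\sigma_0^2}$. By (\ref{30}) we arrive at
$$M_i\le C_g\exp\Big(C\sum_j\sigma_j^2\Big)\le C_gK^{C\epsilon^2}\,.$$
We fix $\epsilon_0$ so small that the last exponent is at most $\frac18$. Then (\ref{32}) follows from (\ref{33}).

\medskip\noindent{\bf Part IV:} Variation of the times.

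Classical solutions depend differentiably on smooth data and on the initial time. Let $i<n$ and $v=\Pi(J_{\lambda_i}\phi^{(i+1)})$. This map does not depend on $t_i$, and $\phi^{(i)}[t_i]=v[t_i]$. We differentiate this relation with respect to $t_i$. The normal part of $\Box v$ is $-A(v)(\partial^\alpha v,\partial_\alpha v)$, which equals $\Box\phi^{(i)}$ at the time $t_i$. So the Jacobi field $W=\partial\phi^{(i)}/\partial t_i$ has the data
$$W[t_i]=\big(0,-e_{\lambda_i}(\phi^{(i+1)})(t_i)\big)\,.$$
By the choice of $V^{(1)}[t_0]$, the conservation of $\omega$ and (\ref{24}), we get
\begin{equation}\label{36}
\frac{\partial\Phi}{\partial t_i}=\omega(\bfX_i,W[t_i])=-\int V^{(i)}(t_i)\cdot e_{\lambda_i}(\phi^{(i+1)})(t_i)\,dx\,.
\end{equation}
By Part I the function $\Phi$ is Lipschitz in $t_n$. On $B_3$, which contains the support of $\bfX_n$, we have $\cT_{\lambda_n}\bff(s)=\Pi(J_{\lambda_n}u)[s]$. Hence (\ref{36}) also holds for $i=n$ and almost all $t_n$, with $u$ in place of $\phi^{(n+1)}$.

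For $\zeta\in[0,1]$ consider the nested grids $\Gamma_i=\zeta+h_i\mathbb Z$, $1\le i<n$. For $0\le s\le t_0$ let $t_i(s)$ be the minimum of $t_0$ and of the first point of $\Gamma_i$ strictly to the right of $s$. The times $(t_1(s),\dots,t_{n-1}(s),s)$ are admissible. Let $\Psi(s)$ be the value of $\Phi$ at these times, and define
$$\Phi_{K,n}(\zeta)=\Psi(0)\,.$$
This number depends on $u$ only through $u[0]$. For $s=t_0$ all times equal $t_0$, so Lemma \ref{L4}(a) gives
\begin{equation}\label{37}
\Big|\Psi(t_0)-\int g\cdot u(t_0)\,dx\Big|\le C_g\sum_{i\ge1}\lambda_i^{-1}\le C_gK^{-3}\,.
\end{equation}
We have to estimate the variation of $\Psi$.

\noindent{\bf Case 1:} The intervals between grid points.\\
Here only $t_n$ moves. By (\ref{36}), (\ref{32}) and (\ref{21}) the total contribution of these intervals is at most
$$C_gK^{1/16}\int_0^{t_0}\sup_{|z|\le2/\lambda_n}\int_{B_4}|u^z-u|\,|\partial u|^2\,dx\,dt\,.$$
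For fixed $t$ the differences $u^z-u$ are bounded and tend to zero in measure as $z\to0$. By dominated convergence the expression tends to zero as $n\to\infty$. It does not depend on $\zeta$.

\noindent{\bf Case 2:} The jump at a grid point $s\in(0,t_0)$.\\
Let $j$ be minimal with $s\in\Gamma_j$. The left limit of $\Psi$ at $s$ corresponds to $t_j=\dots=t_n=s$. We move $t_j,t_{j+1},\dots,t_{n-1}$, one after the other and in this order, from $s$ to $t_j(s),\dots,t_{n-1}(s)$. The times stay admissible.

While $t_i$ moves we have $t_{i+1}=\dots=t_n=s$. So $\phi=\phi^{(i+1)}$ is the solution with
$$\phi[s]=\cT_{\lambda_{i+1}}\cdots\cT_{\lambda_n}\bff(s)\,.$$
Put $b_i(s)^2=\sum_kw_k^{(i)}\dy{\phi[s]}{k}^2$. This defines a continuous function on $[0,t_0]$, independent of $\zeta$, and $\beta_i\sim b_i(s)$. Applying (\ref{30}) to the admissible times $(s,\dots,s)$ we find
\begin{equation}\label{38}
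\sum_ib_i(s)^2\lesssim\epsilon^2\qquad(0\le s\le t_0)\,.
\end{equation}

Let $2^{k_i}=1/h_i$ and $|z|\le2/\lambda_i$. By Bernstein's inequality $\|\partial\phi_{\le k_i}\|_{L^4}^2\lesssim h_i^{-1}\beta_i^2$. Hence at each time $t\in[0,1]$
\begin{align*}
\int|\phi^z-\phi|\,|\partial\phi|^2dx&\lesssim\|\phi^z-\phi\|_{L^\infty}\|\partial\phi_{>k_i}\|_{L^2}^2+\|\phi^z-\phi\|_{L^2}\|\partial\phi_{\le k_i}\|_{L^4}^2\\
&\lesssim\Big(\sum_k\min(1,2^k/\lambda_i)\|\phi_k(t)\|_{L^\infty}+K^{-1}\Big)b_i(s)^2\,.
\end{align*}
We use (\ref{21}) and the Strichartz estimate in (\ref{5}), and obtain
$$\int_s^{t_i(s)}\|e_{\lambda_i}(\phi)\|_{L^1}\,dt\lesssim\big(h_i^{7/8}\lambda_i^{-1/8}+h_iK^{-1}\big)b_i(s)^2\lesssim K^{-1/8}h_ib_i(s)^2\,.$$
By (\ref{36}) and (\ref{32}) the sum of the absolute values of all jumps is at most
$$C_gK^{-1/16}\sum_{i=1}^{n-1}\ \sum_{s\in\Gamma_i\cap(0,t_0)}h_ib_i(s)^2\,.$$
The integral of the double sum over $\zeta\in[0,1]$ equals $\sum_i\int_0^{t_0}b_i(s)^2ds$, which is $\lesssim\epsilon^2$ by (\ref{38}). Together with Case 1 and (\ref{37}) this proves the proposition.
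\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{T2}}]
Let $u,\tilde u$ be two such solutions. By weak continuity there is a largest $t\in[0,T]$ such that $u[s]=\tilde u[s]$ for all $s\le t$. Suppose that $t<T$. Weak continuity and (\ref{13}) give
$$\limsup_{s\downarrow t}\|\partial u(s)-\partial u(t)\|_{L^2}^2=\limsup_{s\downarrow t}E(s)-E(t)\le\epsilon_0^2/4\,,$$
and the same holds for $\tilde u$. Choose $r>0$ such that $\|\partial u(t)\|_{L^2(B_{8r}(x))}\le\epsilon_0/4$ for all $x$. For some $\tau>0$ the hypothesis of Theorem \ref{T1} then holds on $[t,t+\tau]\times B_{8r}(x)$ for all $x$. Hence $u=\tilde u$ up to the time $t+\tau$, a contradiction.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{T3}}]
Uniqueness follows from Theorem \ref{T2}. For existence fix $\epsilon_1\ll\epsilon_0$, and choose $r$ such that the data have energy at most $\epsilon_1^2$ on every ball of radius $8r$.

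For each $x$ we apply the rescaled extension (\ref{28}) to the data on $B_{8r}(x)$, and solve by the last part of Prop. \ref{P2}. By Theorem \ref{T1}, applied with the radius $r/4$, the restrictions of these solutions to the sets $[0,r/4]\times B_{2r}(x)$ agree on overlaps. They define a solution on $[0,r/4]\times\R^2$ with $\partial u\in C^0_tL^2_{loc}$. It is locally a strong limit of classical solutions, and so it satisfies
$$\partial_t|\partial u|^2=2\,\mathrm{div}(\partial_tu\cdot\nabla u)\,.$$
Integration over forward and backward cones shows that the energy is finite and conserved. Hence $\partial u\in C^0_tL^2$.

Let $[0,T_1)$ be the maximal interval on which there is a solution with $\partial u\in C^0_tL^2$ and constant energy, and suppose that $T_1<\infty$. Then $u$ is a weak solution on $[0,T_1]$, and
$$\lim_{t\uparrow T_1}\|\partial u(t)-\partial u(T_1)\|_{L^2}^2=E(0)-E(T_1)\,.$$
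If this number were at most $\epsilon_1^2/4$, the same radius $r$ could be used for all $u[t]$ with $t$ close to $T_1$. By Theorem \ref{T2} the solution would then continue beyond $T_1$. Thus $E(T_1)<E(0)-\epsilon_1^2/4$.

We restart from $u[T_1]$ and repeat the argument. The pieces form a weak solution, because $u[t]$ is weakly continuous at the junctions. After at most $4E(0)/\epsilon_1^2$ restarts the solution is global.
\end{proof}

\end{document}
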